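\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gam}{\Gamma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title{Chevet type inequality without unconditionality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the operator norm of an arbitrary isotropic log-concave random matrix, acting between two arbitrary normed spaces, by a sum of two terms of Chevet type. The bound involves a weighted chaining functional. It is optimal for every pair of norms among bounds that do not increase under contractions. For $1$-symmetric norms we deduce that the inequality of Adamczak, Lata{\l}a, Litvak, Pajor and Tomczak-Jaegermann holds without their unconditionality assumption. This gives the sharp estimate for norms of submatrices of every isotropic log-concave matrix, and the sharp order of the Restricted Isometry Property for independent log-concave rows. The proof combines the recent solution of the Kannan--Lov\'asz--Simonovits conjecture with a new fact: the operator norm of a centered Lipschitz matrix-valued function obeys an exponentially decaying bound along the Langevin semigroup, with no logarithmic loss.
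\end{abstract}

\section{Introduction}

Fix origin symmetric convex bodies $K\subset\R^N$ and $L\subset\R^n$. For an $n\times N$ matrix $\Gam$ put
$$
\|\Gam:K\to L\|=\sup_{x\in K}\|\Gam x\|_L=\sup_{x\in K,\ y\in L^\circ}\la\Gam x,y\ra ,
$$
where $\|\cdot\|_L$ is the gauge of $L$ and $L^\circ$ is its polar. Let $R(K)$ be the Euclidean radius of $K$. The letters $G$ and $Y$ stand for random vectors whose coordinates are independent, have variance one, and are respectively centered Gaussian and symmetric exponential. For a standard Gaussian matrix, Chevet \cite{Ch} proved that
\begin{equation}\label{chevet}
\E\|\Gam:K\to L\|\le C\big(R(K)\,\E\|G\|_L+R(L^\circ)\,\E\|G\|_{K^\circ}\big).
\end{equation}

A random matrix is called isotropic, log-concave or unconditional if it has that property as a random vector in $\R^{nN}$. The main theorem of Adamczak, Lata{\l}a, Litvak, Pajor and Tomczak-Jaegermann \cite{ALLPT} asserts that a matrix with all three properties satisfies
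\begin{equation}\label{allpt}
\E\|\Gam:K\to L\|\le C\big(R(K)\,\E\|Y\|_L+R(L^\circ)\,\E\|Y\|_{K^\circ}\big).
\end{equation}
They deduced that the largest spectral norm $\Gam_{k,m}$ of a $k\times m$ submatrix obeys
\begin{equation}\label{sub}
\E\Gam_{k,m}\le C\Big(\sqrt m\,\ln\frac{3N}{m}+\sqrt k\,\ln\frac{3n}{k}\Big).
\end{equation}
They also showed that without unconditionality (\ref{allpt}) fails for some $K$ and $L$, and left open whether (\ref{sub}) survives. For matrices with independent rows and $n\le N$, they obtained (\ref{sub}) in \cite{Tail} up to a factor $\sqrt{\ln\ln 3m}$. Lata{\l}a and Strzelecka \cite{LS} later sharpened (\ref{allpt}) to a bound that is optimal in the unconditional class, and asked whether it has a counterpart for arbitrary isotropic log-concave matrices.

The best general bound known to us comes from the comparison theorem of Eldan and Lehec \cite{EL}. Together with the recent dimension-free estimate for third moments \cite{Biz,Let}, it shows that
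$\E\|X\|\le C\sqrt{\ln(ed)}\,\E\|G\|$ for every norm and every isotropic log-concave $X$ in $\R^d$; see \cite[Theorem 1.2]{Biz}. Hence (\ref{chevet}) holds for all isotropic log-concave matrices with the extra factor $\sqrt{\ln(enN)}$. This does not give (\ref{sub}). Even for the spectral norm of a square matrix it gives only $\sqrt{n\ln n}$. Matrix Poincar\'e inequalities \cite{ABY,GKS} also lose a logarithm there.

In Theorem \ref{main} we prove that every isotropic log-concave matrix satisfies
\begin{equation}\label{new}
\E\|\Gam:K\to L\|\le C\big(R(K)\,\gamma^*(L^\circ)+R(L^\circ)\,\gamma^*(K)\big).
\end{equation}
For subsets of $\R^d$, the functional $\gamma^*$ is defined like Talagrand's $\gamma_2$, except that a net of $2^k$ points has the weight $\min\{k,\sqrt{k\ln(e+d/k)}\}$ in place of $\sqrt k$. Inequality (\ref{new}) contains the bound of the previous paragraph. It allows one to replace $\ln(enN)$, in each term of (\ref{chevet}), by the logarithm of the ratio between the dimension and the Dvoretzky dimension of the corresponding space (Corollary \ref{gauss}). In Theorem \ref{converse} we show that, for all $K$ and $L$, (\ref{new}) becomes an equivalence when its left hand side is maximized over $\Gam$ and over contractions of $K$ and $L^\circ$.

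The same proof shows that (\ref{allpt}) itself holds for every isotropic log-concave matrix when $K$ and $L$ are $1$-symmetric, and it is then sharp (Theorem \ref{symm}). This covers all $\ell_p\to\ell_q$ norms and proves (\ref{sub}) in full generality. It also removes the iterated logarithm from the Restricted Isometry Property (RIP) of \cite{Tail}.

We use the solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture. It provides exponential concentration, which in a union bound over a net gives only $n$ for the spectral norm of a square matrix, instead of $\sqrt n$. The main new ingredient is Theorem \ref{decay}. If $(P_t)$ is the Langevin semigroup of a log-concave measure with Poincar\'e constant at most one, and $Z$ is a $1$-Lipschitz function with values in $n\times N$ matrices, then
$$
\E\|P_tZ-\E Z\|\le Ce^{-t/8}\sqrt{n+N}.
$$
Running the semigroup for time $t$ costs $\sqrt t$ times a Gaussian bound. We run it twice, once for each side of the matrix, and in the second run we apply the displayed estimate to a quadratic function.

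Several ideas are borrowed. Splitting a log-concave vector along a stochastic flow goes back to \cite{EL}. The norm used in Section \ref{proofdecay} is inspired by the barrier potentials of \cite{BSS,SV}. Applying a Poincar\'e inequality after an odd nonlinear map is the idea behind Matou\v{s}ek's extrapolation \cite{Mat}.

Our results answer the following question for $1$-symmetric bodies. We do not settle it in general.

\medskip
\noindent{\bf Problem.} {\it Does (\ref{allpt}) hold for all isotropic log-concave $\Gam$ if $\E\|Y\|_L$ and $\E\|Y\|_{K^\circ}$ are replaced by the suprema of $\E\|X\|_L$ and $\E\|X\|_{K^\circ}$ over isotropic log-concave vectors $X$?}
\medskip

Section \ref{prelim} fixes notation and lists the results we rely on. The Chevet type inequalities are proved in Section \ref{secchevet}, and applied to submatrices and the RIP in Section \ref{secrip}. Section \ref{secex} constructs the examples that reverse (\ref{new}). Section \ref{proofdecay} contains the proof of Theorem \ref{decay}.

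\section{Notation and Preliminaries}\label{prelim}

We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. Distances and Lipschitz constants always refer to these norms. For a matrix, $\|\cdot\|$ is the spectral norm. The Euclidean unit ball is $B_2^d$, and $\#A$ is the cardinality of $A$. For a bounded set $T\subset\R^d$ let
$$
R(T)=\sup_{x\in T}|x|,\qquad w(T)=\E\sup_{x\in T}\la G,x\ra .
$$
A body is {\em $1$-symmetric} if it is invariant under permutations and sign changes of the coordinates; its polar is then $1$-symmetric too. Positive absolute constants are denoted by $C,C_1,c$ and may change from line to line. The symbol $\approx$ means equivalence up to such constants.

A random vector is {\em isotropic} if it has mean zero and identity covariance, {\em log-concave} if it has a log-concave density, and {\em unconditional} if its law is invariant under sign changes of the coordinates. If $\Gam$ is isotropic and log-concave, so are $\Gam x$ and $\Gam^\top y$ for unit vectors $x,y$.

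The Poincar\'e constant $C_P(X)$ is the best constant in the inequality $\Var f(X)\le C_P(X)\,\E|\nabla f(X)|^2$ for Lipschitz $f$. The next statement is the KLS conjecture. It was proved by Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL}, building on a criterion of Song and Zhang; see also \cite{BK}.

\begin{theorem}\label{kls}
Every isotropic log-concave random vector $X$ satisfies $C_P(X)\le C$.
\end{theorem}

A Poincar\'e inequality implies exponential concentration \cite[Section 4.4]{BGL}. So for such $X$ and every $1$-Lipschitz $f$,
\begin{equation}\label{conc}
\PP\big(|f(X)-\E f(X)|\ge Cu\big)\le 2e^{-u},\qquad u>0.
\end{equation}
By the union bound, any family of at most $e^k$ such functions, $k\ge1$, satisfies
\begin{equation}\label{expmax}
\E\max_i f_i(X)\le\max_i\E f_i(X)+Ck .
\end{equation}

Call a probability measure $\mu$ {\em regular} if its Poincar\'e constant is at most $1$ and its density is $e^{-V}$, with $V$ smooth, convex and of bounded Hessian. Its Langevin semigroup $(P_t)_{t\ge0}$ is the Markov semigroup generated by $\Delta-\la\nabla V,\nabla\ra$. It preserves $\mu$ and acts entrywise on matrix-valued functions. In this context $\E$ denotes integration against $\mu$. We need four standard facts \cite[Chapters 3--5]{BGL}.
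\begin{enumerate}
\item[(P1)] For $f\in L_2(\mu)$, the curve $t\mapsto P_tf$ in $L_2(\mu)$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$. For Lipschitz $h$ and $t>0$ one has $\E(h\,\partial_tP_tf)=-\E\la\nabla h,\nabla P_tf\ra$.
\item[(P2)] $\Var(P_tf)\le e^{-2t}\Var f$.
\item[(P3)] If $f$ is a $1$-Lipschitz map into a Euclidean space, so is $P_tf$.
\item[(P4)] If $f$ is real and $1$-Lipschitz, then $P_t(e^{\lambda f})\le\exp(\lambda P_tf+\lambda^2t)$ pointwise, for all $\lambda\in\R$.
\end{enumerate}
The last one is Herbst's argument applied to the local logarithmic Sobolev inequality.

\begin{lemma}\label{flow}
Let $\mu$ be regular and let $(f_i)$ be a family of at most $e^k$ real $1$-Lipschitz functions. Then for $t>0$,
$$
\E\max_if_i\le\E\max_iP_tf_i+2\sqrt{tk}.
$$
\end{lemma}

\noindent{\bf Proof.} For $\lambda>0$, Jensen's inequality and (P4) give
$$
P_t(\max_if_i)\le\frac1\lambda\ln\sum_iP_t(e^{\lambda f_i})\le\max_iP_tf_i+\frac k\lambda+\lambda t .
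$$
Optimize in $\lambda$ and integrate. \qed

\medskip

For real $k\ge1$ define
$$
\omega_d(k)=\min\Big\{k,\ \sqrt{k\ln(e+d/k)}\Big\}.
$$
This function is increasing, $\omega_d(1)=1$, $\omega_d(k)\ge\sqrt k$, and $\omega_d(\lambda k)\le\lambda\omega_d(k)$ for $\lambda\ge1$. Since $\ln(e+2u)\le(1+\ln2)\ln(e+u)$ for $u\ge 0$, we also have $\omega_d(2k)\ge1.08\,\omega_d(k)$. Consequently
\begin{equation}\label{geom}
\sum_{j\ge0:\ 2^j\le k}\omega_d(2^j)\le C\omega_d(k).
\end{equation}
For a bounded set $T\subset\R^d$ put
$$
\gamma^*(T)=\inf\ \sup_{x\in T}\sum_{j\ge0:\ 2^j\le d}\omega_d(2^j)\dist(x,T_j),
$$
the infimum being over sets $T_j\subset\R^d$ with $T_0=\{0\}$ and $\#T_j\le2^{2^j}$.

We use Talagrand's theorems \cite[Theorems 2.1.1 and 5.2.7]{Tal} in the following form. For part (b) one takes a common refinement of the partitions associated with $\gamma_2$ and $\gamma_1$.

\begin{theorem}\label{mm}
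Let $T\subset\R^d$ be an origin symmetric convex body. For each of the two inequalities below there are maps $\pi_j:T\to T$, $j\ge0$, with $\pi_0\equiv0$ and $\#\pi_j(T)\le2^{2^j}$, such that it holds for all $x\in T$:
\begin{enumerate}
\item[(a)] $\sum_j2^{j/2}|x-\pi_jx|\le Cw(T)$;
\item[(b)] $\sum_j\big(2^{j/2}|x-\pi_jx|+2^j\|x-\pi_jx\|_\infty\big)\le C\,\E\|Y\|_{T^\circ}$.
\end{enumerate}
\end{theorem}

Finally, by a result of Bobkov and Nazarov \cite{BN}, an isotropic log-concave unconditional vector $X$ satisfies
\begin{equation}\label{bn}
(\E|\la X,u\ra|^p)^{1/p}\le C(\sqrt p\,|u|+p\|u\|_\infty),\qquad p\ge2 .
\end{equation}

\section{Chevet type inequality}\label{secchevet}

\begin{theorem}\label{main}
Let $\Gam$ be an isotropic log-concave $n\times N$ matrix. For all nonempty bounded sets $T\subset\R^N$ and $S\subset\R^n$,
$$
\E\sup_{x\in T,\ y\in S}\la\Gam x,y\ra\le C\big(R(T)\gamma^*(S)+R(S)\gamma^*(T)\big).
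$$
In particular, (\ref{new}) holds for all origin symmetric convex bodies $K$ and $L$.
\end{theorem}

\begin{theorem}\label{symm}
Let $\Gam$ be an isotropic log-concave $n\times N$ matrix, and let $K\subset\R^N$, $L\subset\R^n$ be origin symmetric convex bodies. Assume that either
\begin{enumerate}
\item[(i)] $K$ and $L$ are $1$-symmetric, or
\item[(ii)] the law of $\Gam$ is unchanged when a whole row or a whole column is multiplied by $-1$.
\end{enumerate}
Then
$$
\E\|\Gam:K\to L\|\le C\big(R(K)\,\E\|Y\|_L+R(L^\circ)\,\E\|Y\|_{K^\circ}\big).
$$
\end{theorem}

\noindent{\bf Example.} Let $1\le p,q\le\infty$ and $1/p+1/p'=1$. By part (i), every isotropic log-concave matrix satisfies
\begin{align*}
\E\|\Gam:\ell_p^N\to\ell_q^n\|\le{}& C\min\{q,\ln(en)\}\,n^{1/q}N^{(1/2-1/p)_+}\\
&+C\min\{p',\ln(eN)\}\,N^{1/p'}n^{(1/q-1/2)_+}.
\end{align*}
In particular, $\E\|\Gam\|\le C(\sqrt n+\sqrt N)$.

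\medskip

\noindent{\bf Remarks. 1.} Part (i) is sharp for every pair of $1$-symmetric bodies. Take $x\in K$ and $U\in O(N)$ with $Ux=R(K)e_1$. If $\Gam_0$ has independent symmetric exponential entries of variance one, then $\Gam_0U$ is isotropic and log-concave, and $\E\|\Gam_0Ux\|_L=R(K)\E\|Y\|_L$. The other term is reached by transposition. Thus
$$
\sup_\Gam\E\|\Gam:K\to L\|\approx R(K)\,\E\|Y\|_L+R(L^\circ)\,\E\|Y\|_{K^\circ}.
$$
{\bf 2.} Part (ii) contains \cite[Theorem 3.1]{ALLPT}. It is a simple variant of the chaining argument given there; the substance of the theorem is part (i). By \cite[Theorem 5.1]{ALLPT}, one cannot drop both assumptions.
\\
{\bf 3.} In Theorems \ref{main} and \ref{symm}(i), isotropy is used only through $\E\Gam=0$ and Theorem \ref{kls}. Without appealing to that theorem, the proofs give the same bounds for every centered log-concave $\Gam$, with $C\sqrt{C_P(\Gam)}$ in place of $C$.

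\medskip

The proofs rest on the following estimate, established in Section \ref{proofdecay}.

\begin{theorem}\label{decay}
Let $\mu$ be a regular measure on $\R^\ell$ and let $Z$ be a $1$-Lipschitz map from $\R^\ell$ to the $n\times N$ matrices. Then for all $t\ge0$,
$$
\E\|P_tZ-\E Z\|^2\le Ce^{-t/4}(n+N).
$$
\end{theorem}

We first treat a single scale. It is essential that each cardinality below is paired only with the dimension on its own side of the matrix.

\begin{lemma}\label{single}
Let $\Gam$ be an isotropic log-concave $n\times N$ matrix and $k,m\ge1$. If $S\subset B_2^n$ and $T\subset B_2^N$ satisfy $\#S\le e^k$ and $\#T\le e^m$, then
$$
\E\max_{x\in T,\ y\in S}\la\Gam x,y\ra\le C\big(\omega_n(k)+\omega_N(m)\big).
$$
\end{lemma}

\noindent{\bf Proof.} Put $s=8\ln(e+n/k)$ and $t=8\ln(e+N/m)$. We start by showing that
\begin{equation}\label{roots}
\E\max_{x\in T,\ y\in S}\la\Gam x,y\ra\le C(\sqrt{sk}+\sqrt{tm}).
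\end{equation}
Transposing if necessary, assume $s\le t$. Then
\begin{equation}\label{times}
ne^{-t/8}\le ne^{-s/8}\le k,\qquad Ne^{-t/8}\le m.
\end{equation}

Let $X=c(\Gam+\Gam')$, where $\Gam'$ is an independent standard Gaussian matrix. Convolution with a Gaussian preserves log-concavity and produces a smooth potential with bounded Hessian. Also $C_P(X)\le c^2(C_P(\Gam)+1)$. By Theorem \ref{kls}, the law $\mu$ of $X$ is therefore regular for a small absolute constant $c$. By Jensen's inequality it suffices to prove (\ref{roots}) for $X$, which we regard as the identity map on $(\R^{nN},\mu)$.

Let $Z=P_sX$. This map is centered and $1$-Lipschitz. Lemma \ref{flow} gives
\begin{equation}\label{first}
\E\max_{x\in T,\ y\in S}\la Xx,y\ra\le2\sqrt{s(k+m)}+\E\max_{x\in T}|Zx| .
\end{equation}
By Theorem \ref{decay}, $\rho:=\E\|Z\|\le C\sqrt{n+N}$. Define $\tilde Z$ by replacing each singular value $\sigma$ of $Z$ with $\min\{\sigma,\rho\}$. This is the nearest point projection of $Z$ onto the convex set $\{\|\cdot\|\le\rho\}$, so $\tilde Z$ is $1$-Lipschitz. The Poincar\'e inequality gives
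\begin{equation}\label{trunc}
\E\|Z-\tilde Z\|=\E(\|Z\|-\rho)_+\le1 .
\end{equation}

Let $M=\tilde Z^\top\tilde Z$. For $x\in B_2^N$, property (P2) applied to the $n$ coordinates of $Xx$ yields
$$
\la(\E M)x,x\ra=\E|\tilde Zx|^2\le\E|Zx|^2\le ne^{-2s}\le k .
$$
The map $M$ is $2\rho$-Lipschitz with values in $N\times N$ matrices. So Theorem \ref{decay} and (\ref{times}) give
$$
\E\|P_tM-\E M\|\le C\rho\sqrt N e^{-t/8}\le C(n+N)e^{-t/8}\le C(k+m).
$$
For $x\in T$ the function $|\tilde Zx|$ is $1$-Lipschitz, and
$$
P_t|\tilde Zx|\le\la(P_tM)x,x\ra^{1/2}\le\big(k+\|P_tM-\E M\|\big)^{1/2}.
$$
A second application of Lemma \ref{flow} now shows that
$$
\E\max_{x\in T}|\tilde Zx|\le2\sqrt{tm}+C\sqrt{k+m}.
$$
Together with (\ref{first}), (\ref{trunc}) and $1\le s\le t$, this proves (\ref{roots}).

It remains to handle the minima in the definition of the weights. Fix a unit vector $y$ and apply (\ref{roots}) and (\ref{expmax}) to the $1\times N$ matrix $y^\top\Gam$. We get $\E\max_{x\in T}\la\Gam x,y\ra\le C\omega_N(m)$, and by homogeneity this holds for all $y\in B_2^n$. By (\ref{expmax}), the expectation in the lemma is thus at most $C(k+\omega_N(m))$. By symmetry it is also at most $C(\omega_n(k)+m)$. These two bounds and (\ref{roots}) cover all cases. \qed

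\medskip

Call a sequence $A=(A_j)_{j\ge0}$ of subsets of $\R^d$ {\em admissible} if $A_0=\{0\}$, each $A_j$ is a nonempty union of at most $2^{2^j}$ linear subspaces of dimension at most $2^j$, and $A_j=\R^d$ when $2^j>d$. Set
$$
[x]_A=\sum_{j\ge0}\omega_d(2^j)\dist(x,A_j).
$$

\begin{lemma}\label{chain}
Let $\Gam$ be an isotropic log-concave $n\times N$ matrix, and let $A$ and $A'$ be admissible in $\R^n$ and $\R^N$ respectively. There is a random variable $\eta\ge0$ with $\E\eta\le C$ such that
$$
\la\Gam x,y\ra\le\eta\big(|x|\,[y]_A+|y|\,[x]_{A'}\big)\qquad\mbox{for all }x\in\R^N,\ y\in\R^n .
$$
\end{lemma}

\noindent{\bf Proof.} Write $a_i=\omega_n(2^i)$ and $b_j=\omega_N(2^j)$. We match the levels of the two chains by their weights. For $i,j\ge1$ let
$$
J(i)=\max\{j\ge0:b_j\le a_i\},\qquad I(j)=\max\{i\ge0:a_i<b_j\}.
$$
Let $y_i$ be a point of $A_i$ nearest to $y$, and $x_j$ a point of $A_j'$ nearest to $x$. These points are orthogonal projections onto subspaces, so $|y_i|\le|y|$ and $|x_j|\le|x|$. Expand $\la\Gam x,y\ra$ as the finite sum of the terms $\la\Gam(x_j-x_{j-1}),y_i-y_{i-1}\ra$, $i,j\ge1$, and split it according to whether $b_j\le a_i$. This gives
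\begin{equation}\label{split}
\la\Gam x,y\ra=\sum_{i\ge1}\la\Gam x_{J(i)},y_i-y_{i-1}\ra+\sum_{j\ge1}\la\Gam(x_j-x_{j-1}),y_{I(j)}\ra .
\end{equation}
Define
$$
\xi_i=\sup\big\{\la\Gam u,v\ra:\ u\in A'_{J(i)}\cap B_2^N,\ v\in(A_i+A_{i-1})\cap B_2^n\big\}.
$$
The set $A_i+A_{i-1}$ is a union of at most $2^{2^{i+1}}$ subspaces of dimension at most $2^{i+1}$. The unit ball of a subspace of dimension $r$ has a $1/2$-net with at most $5^r$ points, and lies in twice the convex hull of this net. Hence Lemma \ref{single} gives
$$
\E\xi_i\le C\big(\omega_n(3\cdot2^{i+1})+\omega_N(3\cdot2^{J(i)})\big)\le Ca_i .
$$
Each $\xi_i$ is a $1$-Lipschitz function of $\Gam$, and $a_i\ge2^{i/2}$. So $\eta_1=\sup_i\xi_i/a_i$ satisfies
$$
\E\eta_1\le C+\sum_ia_i^{-1}\E|\xi_i-\E\xi_i|\le C.
$$
Since $a_i\le2a_{i-1}$, the first sum in (\ref{split}) is at most
$$
\eta_1|x|\sum_{i\ge1}a_i\big(\dist(y,A_i)+\dist(y,A_{i-1})\big)\le3\eta_1|x|\,[y]_A .
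$$
The second sum is estimated in the same way, with the two sides exchanged. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{main}.} Take sets $S_j$ and $T_j$ as in the definitions of $\gamma^*(S)$ and $\gamma^*(T)$. Replace each of their points by its linear span, and use the whole space at the remaining levels. The resulting sequences are admissible, and no distance has increased. Apply Lemma \ref{chain} and pass to the infimum. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{symm}.} (i) By Lemma \ref{chain}, it suffices to find an admissible sequence $A$ in $\R^d$ such that
\begin{equation}\label{symgoal}
\sup_{x\in T}[x]_A\le C\,\E\sup_{x\in T}\la Y,x\ra
\end{equation}
for every $1$-symmetric $T\subset\R^d$.

Put $k_l=l\log_2(ed/l)$ for $1\le l\le d$. For $2^j\le d$, let $m_j$ be the largest $l$ with $k_l\le2^j$, or $0$ if there is none. Let $A_j$ consist of the vectors with at most $m_j$ nonzero coordinates. For $2^j>d$ let $A_j=\R^d$. This sequence is admissible because $\binom dl\le2^{k_l}$ and $l<k_l$.

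Let $x^*$ be the nonincreasing rearrangement of $(|x_i|)$, and write $x^*=\sum_l\alpha_l(e_1+\dots+e_l)$ with $\alpha_l\ge0$. Then $\dist(x,A_j)\le\sum_{l>m_j}\alpha_l\sqrt l$ for $2^j\le d$, and $l>m_j$ implies $2^j<k_l$. By (\ref{geom}),
$$
[x]_A\le C\sum_l\alpha_l\sqrt l\,\omega_d(k_l)\le C\sum_l\alpha_l\,l\ln(ed/l).
$$
On the other hand, $\E Y_i^*=2^{-1/2}\sum_{r=i}^d1/r$, so $\sum_{i\le l}\E Y_i^*\ge c\,l\ln(ed/l)$. If $x\in T$, the symmetry of $T$ gives
$$
\E\sup_{u\in T}\la Y,u\ra\ge\sum_ix_i^*\,\E Y_i^*\ge c\sum_l\alpha_l\,l\ln(ed/l).
$$
This proves (\ref{symgoal}).

(ii) Take maps $\pi_j$ on $K$ and on $L^\circ$ from Theorem \ref{mm}(b), and write
$$
\la\Gam x,y\ra=\sum_{j\ge1}\Big(\la\Gam(\pi_jx-\pi_{j-1}x),\pi_jy\ra+\la\Gam\pi_{j-1}x,\pi_jy-\pi_{j-1}y\ra\Big).
$$
As $x$ and $y$ vary, at most $2\cdot8^{2^j}$ random variables occur at level $j$. Divide each nonzero one by its $L_p$ norm, $p=2^{j+2}$. Let $\eta$ be the supremum of the absolute values of these quotients over all levels. For $u\ge2$,
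$$
\PP(\eta>u)\le2\sum_{j\ge1}(8u^{-4})^{2^j}\le Cu^{-8},
$$
so $\E\eta\le C$. Under assumption (ii), $\Gam^\top v$ and $\Gam u$ are unconditional for all fixed $v$ and $u$. By (\ref{bn}), the $L_p$ norm of the first term at level $j$ is at most
$$
CR(L^\circ)\big(2^{j/2}|\pi_jx-\pi_{j-1}x|+2^j\|\pi_jx-\pi_{j-1}x\|_\infty\big).
$$
The sum of these quantities over $j$ is at most $CR(L^\circ)\E\|Y\|_{K^\circ}$. Likewise the second terms contribute at most $CR(K)\E\|Y\|_L$. \qed

\medskip

For an origin symmetric convex body $T$ put $k(T)=(w(T)/R(T))^2$. This is the Dvoretzky dimension of the norm $\|\cdot\|_{T^\circ}$, and it is at least $2/\pi$.

\begin{cor}\label{gauss}
For every isotropic log-concave $n\times N$ matrix $\Gam$ and all origin symmetric convex bodies $K\subset\R^N$, $L\subset\R^n$,
\begin{align*}
\E\|\Gam:K\to L\|\le{}&CR(K)\,\E\|G\|_L\sqrt{\ln\big(e+n/k(L^\circ)\big)}\\
&+CR(L^\circ)\,\E\|G\|_{K^\circ}\sqrt{\ln\big(e+N/k(K)\big)} .
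\end{align*}
Moreover, for $u>0$, the norm $\|\Gam:K\to L\|$ exceeds its mean by more than $CuR(K)R(L^\circ)$ with probability at most $2e^{-u}$.
\end{cor}

\noindent{\bf Proof.} Let $T\subset\R^d$ be $K$ or $L^\circ$, and $k=k(T)$. Take $T_j=\pi_j(T)$ from Theorem \ref{mm}(a). By (\ref{geom}), the levels with $2^j\le k$ contribute at most $CR(T)\sqrt{k\ln(e+d/k)}$ to $\gamma^*(T)$. At the other levels, $\omega_d(2^j)\le2^{j/2}\sqrt{\ln(e+d/k)}$. Hence $\gamma^*(T)\le Cw(T)\sqrt{\ln(e+d/k)}$, and Theorem \ref{main} applies. The last statement follows from (\ref{conc}). \qed

\section{Norms of submatrices and RIP}\label{secrip}

Let $U_m(N)$ be the set of unit vectors in $\R^N$ with at most $m$ nonzero coordinates. Then $\Gam_{k,m}=\|\Gam:K\to L\|$ for $K=\conv U_m(N)$ and $L^\circ=\conv U_k(n)$. These two bodies are $1$-symmetric and have radius one. By \cite[Lemma 4.1]{ALLPT}, $\E\|Y\|_{K^\circ}\approx\sqrt m\ln(3N/m)$, and similarly for $L$. So Theorem \ref{symm}(i) and (\ref{conc}) give the following result.

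\begin{theorem}\label{subm}
Let $\Gam$ be an isotropic log-concave $n\times N$ matrix, $1\le k\le n$ and $1\le m\le N$. Then (\ref{sub}) holds. Moreover, for $u>0$, with probability at least $1-2e^{-u}$,
$$
\Gam_{k,m}\le C\Big(\sqrt m\,\ln\frac{3N}m+\sqrt k\,\ln\frac{3n}k+u\Big).
$$
\end{theorem}

\noindent{\bf Remark.} The matrix with independent exponential entries reverses (\ref{sub}) for all $k,m,n,N$; see \cite[Section 4]{ALLPT}.

\medskip

The restricted isometry constant of order $m$ of an $n\times N$ matrix $M$ is $\delta_m(M)=\sup_{x\in U_m(N)}\big||Mx|^2-1\big|$. We pass from submatrices to $\delta_m$ by Bourgain's truncation argument, as in \cite{Tail}.

\begin{theorem}\label{rip}
Let the rows $X_1,\dots,X_n$ of $\Gam$ be independent isotropic log-concave vectors in $\R^N$. Let $1\le m\le N$, $h=m\ln(3N/m)$ and $b=m\ln^2(3N/m)$. If $b\le n$, then with probability at least $1-4e^{-\sqrt b}$,
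$$
\delta_m(\Gam/\sqrt n)\le C\Big(\sqrt{\frac hn}+\frac bn\Big).
$$
\end{theorem}

\noindent{\bf Remark.} Thus, for $0<\theta<1$, the bound $\delta_m\le\theta$ holds with this probability once $n\ge C\max\{h/\theta^2,b/\theta\}$. The corresponding condition in \cite{Tail} is $n\ge C(\theta)\,b\ln\ln3m$. As noted there, for fixed $\theta$ the order $b$ cannot be improved.

\medskip

\noindent{\bf Proof.} Let $\mathcal N$ be the union of $1/4$-nets in the unit spheres of the $m$-dimensional coordinate subspaces, with $\#\mathcal N\le\binom Nm9^m\le e^{3h}$. Then
$$
\delta_m(\Gam/\sqrt n)\le2\max_{x\in\mathcal N}\Big|\frac1n\sum_i\la X_i,x\ra^2-1\Big| .
$$
Put $\lambda=\ln(3n/b)>1$ and $k=\lceil b/\lambda^2\rceil\le n$. We have $b\le k\lambda^2$ and $\ln(3n/k)\le\lambda+2\ln\lambda\le3\lambda$. The matrix $\Gam$ is isotropic and log-concave. So if $B=C_1\lambda$ with $C_1$ large enough, Theorem \ref{subm} gives $\Gam_{k,m}\le B\sqrt k$ with probability at least $1-2e^{-\sqrt b}$. On this event, for each $x\in\mathcal N$, fewer than $k$ indices satisfy $|\la X_i,x\ra|>B$. Therefore
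$$
\sum_i(\la X_i,x\ra^2-B^2)_+\le\Gam_{k,m}^2\le C(b+\lambda^2).
$$
For $C_1$ large, (\ref{conc}) also gives $\E(\la X_i,x\ra^2-B^2)_+\le Ce^{-\lambda}\le Cb/n$.

The variables $\zeta_i(x)=\min\{\la X_i,x\ra^2,B^2\}$, $i\le n$, are independent, bounded by $B^2$, and have variance at most $C$. By Bernstein's inequality and the union bound, with probability at least $1-2e^{-h}$,
$$
\max_{x\in\mathcal N}\Big|\frac1n\sum_i(\zeta_i(x)-\E\zeta_i(x))\Big|\le C\Big(\sqrt{\frac hn}+\frac{\lambda^2h}n\Big).
$$
To finish, note that $1\le\sqrt b\le h\le b\le n$, and hence
$\lambda^2/n\le\lambda^2h/n\le(h/n)\ln^2(3n/h)\le C\sqrt{h/n}$. \qed

\section{Examples showing optimality}\label{secex}

By a {\em contraction} of $\R^d$ we mean a $1$-Lipschitz map $\varphi:\R^d\to\R^d$ with $\varphi(0)=0$. Contractions do not increase $R$ or $\gamma^*$. By the Sudakov--Fernique inequality, the Gaussian widths in (\ref{chevet}) behave in the same way. The next theorem says that, up to a constant, Theorem \ref{main} gives the smallest valid bound with this monotonicity.

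\begin{theorem}\label{converse}
For all origin symmetric convex bodies $K\subset\R^N$ and $L\subset\R^n$,
$$
\sup_{\Gam,\varphi,\psi}\ \E\sup_{x\in K,\ y\in L^\circ}\la\Gam\varphi(x),\psi(y)\ra\approx R(K)\gamma^*(L^\circ)+R(L^\circ)\gamma^*(K),
$$
where $\Gam$ runs over isotropic log-concave matrices, and $\varphi,\psi$ over contractions of $\R^N$ and $\R^n$.
\end{theorem}

\noindent{\bf Proof.} The upper bound follows from Theorem \ref{main}. For the lower bound we show that every bounded $T\subset\R^d$ containing $0$ satisfies
\begin{equation}\label{lower}
\gamma^*(T)\le C\mathcal E(T),\qquad\mbox{where}\quad\mathcal E(T)=\sup_\varphi\E\sup_{x\in T}\la Y,\varphi(x)\ra
\end{equation}
and $\varphi$ runs over contractions. This suffices. Indeed, the matrix with independent exponential entries and the contraction $\psi(y)=|y|e_1$ give the lower bound $R(L^\circ)\mathcal E(K)$, and the other term is symmetric.

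The sum defining $\gamma^*$ is finite, so by approximation we may assume that $T$ is finite. We may also assume $T\ne\{0\}$. Let $J=\lfloor\log_2d\rfloor$ and $a_j=\omega_d(2^j)$.

\smallskip
\noindent{\it One scale.} For $k=2^j\le d$ put $p=\min\{k,1+\lfloor\frac12\log_2(d/k)\rfloor\}$, $m=\lfloor k/p\rfloor$ and $d_j=m2^p\le2\sqrt{dk}$. Split the coordinates of $\R^{d_j}$ into $m$ groups of size $2^p$. Consider the unit vectors that have exactly one nonzero entry, equal to $m^{-1/2}$, in each group. There are $2^{mp}\le2^k$ of them. List them as $v_1,\dots,v_{2^k}$, allowing repetitions. Then
\begin{equation}\label{block}
\E\max_l\la Y,v_l\ra\ge c\sqrt m\,p\ge c\sqrt{kp}\ge ca_j .
\end{equation}

\smallskip
\noindent{\it Growth.} For nonempty $P\subset T$ and $j\le J$, let $F_j(P)$ be the supremum of $\E\max_{x\in P}\la Y,\varphi(x)\ra$ over $1$-Lipschitz maps $\varphi:P\to\bigoplus_{i=j}^J\R^{d_i}$. Translating $\varphi$ does not change this expectation. The quantity $F_j(P)$ is nonnegative and nonincreasing in $j$. By Kirszbraun's extension theorem it is nondecreasing in $P$. Since $\sum_jd_j\le7d$, splitting the coordinates into seven groups gives $F_0(T)\le7\mathcal E(T)$.

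Let $x_1,\dots,x_M\in T$, $M=2^{2^j}$, have mutual distances at least $\delta$, where $j<J$. Put $H_l=T\cap B(x_l,\delta/8)$, with $B(x,r)$ the closed Euclidean ball. We claim that
\begin{equation}\label{growth}
F_j\Big(\bigcup_lH_l\Big)\ge c\delta a_j+\min_lF_{j+1}(H_l).
\end{equation}
Take $1$-Lipschitz maps $\varphi_l:H_l\to\bigoplus_{i>j}\R^{d_i}$ with $\varphi_l(x_l)=0$, and define $\varphi(x)=(\delta v_l/4)\oplus\varphi_l(x)$ on $H_l$. Points in different sets $H_l$ are at distance at least $3\delta/4$, and their images are at distance at most $\delta/2+\delta/4$. So $\varphi$ is $1$-Lipschitz. The index $l$ attaining the maximum in (\ref{block}) depends only on the $j$-th block of $Y$, and is independent of the later blocks. Restricting the maximum to this $H_l$ gives (\ref{growth}).

\smallskip
\noindent{\it Partitions.} We now run a version of Talagrand's partitioning scheme \cite[Chapter 1]{Tal}. Put $f_j(x,r)=F_j(T\cap B(x,r))$. Each cell of our partitions has a center and a radius, and lies in the corresponding ball. At level $0$ the only cell is $T$, with center $0$ and radius $R(T)$.

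A cell of level $j<J$ and radius $r$ is split as follows. For $l=1,\dots,2^{2^j}-1$, as long as points remain, choose a remaining point $x_l$ that maximizes $f_{j+1}(\cdot,r/32)$. Remove the remaining points of $B(x_l,r/4)$; they form a new cell with center $x_l$ and radius $r/4$. Whatever is left at the end forms one more cell, which keeps the old center and radius. If $x$ lies in this last cell, apply (\ref{growth}) with $\delta=r/4$ to the points $x_l$ together with $x$. By the greedy choice the minimum is attained at $x$, so
\begin{equation}\label{stay}
cra_j\le f_j(x,3r)-f_{j+1}(x,r/32).
\end{equation}

There are at most $2^{2^j}$ cells at level $j$. Let $T_j$ be the set of their centers. Fix $x\in T$ and let $r_j$ be the radius of its cell at level $j$, so that $\dist(x,T_j)\le r_j$. Let $I=\{j<J:r_{j+1}=r_j\}$. Then (\ref{stay}) holds with $r=r_j$ for $j\in I$, while $r_{j+1}=r_j/4$ for the other $j<J$. As $a_{j+1}\le2a_j$,
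$$
\sum_{j\le J}r_ja_j\le R(T)+\frac12\sum_{j\le J}r_ja_j+2\sum_{j\in I}r_ja_j .
$$
For each $i$, let $j(i)$ be the largest $j\in I$ with $r_j=4^{-i}R(T)$, if there is one. By (\ref{geom}), the sum over $I$ is at most $C\sum_ir_{j(i)}a_{j(i)}$. If $i'\ge i+4$, then $j(i')\ge j(i)+1$ and $3r_{j(i')}\le r_{j(i)}/32$. So the bounds (\ref{stay}) telescope along each residue class of $i$ modulo $4$. We obtain
$$
\sum_{j\le J}r_ja_j\le C(R(T)+F_0(T)).
$$
Finally, the contraction $x\mapsto|x|e_1$ shows that $R(T)\le C\mathcal E(T)$, because $0\in T$. This proves (\ref{lower}). \qed

\section{Proof of Theorem \ref{decay}}\label{proofdecay}

We replace the spectral norm by a smooth norm $z$, and construct an odd map $F$ with $|F|=z$ whose derivative is controlled by the Hessian of $z^2$. The Poincar\'e inequality for $F(P_tZ)$ then becomes a differential inequality for $\E z(P_tZ)^2$. Let $\mathcal S_d$ denote the space of real symmetric $d\times d$ matrices.

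\begin{lemma}\label{norm}
For every $b\ge1$ there are a norm $z$ on $\mathcal S_d$ and an odd, $1$-homogeneous map $F:\mathcal S_d\to\mathcal S_d$, both smooth away from $0$, such that $|F(A)|=z(A)$ and
\begin{equation}\label{equiv}
\|A\|\le z(A)\le3\max\{\|A\|,|A|/\sqrt b\}.
\end{equation}
Moreover, let $A\ne0$, and let $H_1,\dots,H_\ell\in\mathcal S_d$ satisfy $\sum_k\la H_k,M\ra^2\le|M|^2$ for every $d\times d$ matrix $M$. Then, with $\Phi=z^2$,
\begin{equation}\label{key}
\sum_k|DF(A)[H_k]|^2\le2\sum_kD^2\Phi(A)[H_k,H_k]+1024\,b .
\end{equation}
If $b=d$, the left hand side of (\ref{key}) is also at most $1500\,d$.
\end{lemma}

\noindent{\bf Proof.} For $x\in(-1,1)$ put
$$
r_x=\frac1{1-x^2},\qquad g(x)=r_x^3-1,\qquad q(x)=xr_x^2 .
$$
The function $g$ is even and convex, $g'(x)=6xr_x^4$, and $xg'(x)=6q(x)^2\ge g(x)$. For a smooth function $f$ write $f[x,y]=(f(x)-f(y))/(x-y)$, with $f[x,x]=f'(x)$. We use the Daleckii--Krein formula \cite[Section V.3]{Bh}. It states that if $W$ is diagonal with entries $x_i$, then the derivative of $W\mapsto f(W)$ in the direction $U$ has entries $f[x_i,x_j]U_{ij}$.

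\smallskip
\noindent{\it Construction.} The function $\Psi(W)=\tr g(W)$ is smooth, even and convex on $\{\|W\|<1\}$. It vanishes at $0$ and tends to infinity at the boundary. Let $z$ be the norm with unit ball $\{\|W\|<1,\ \Psi(W)\le b\}$. Since $g(x)\le9x^2$ for $|x|\le1/3$, (\ref{equiv}) holds. In particular, $z$ is $3$-Lipschitz. For $A\ne0$ set
$$
W=\frac A{z(A)},\qquad Q=|q(W)|^2,\qquad F(A)=z(A)\frac{q(W)}{\sqrt Q},
$$
and let $F(0)=0$. Then
$$
\Psi(W)=b,\qquad\la\nabla\Psi(W),W\ra=6Q\ge b.
$$
By the implicit function theorem, $z$ and $F$ are smooth away from $0$.

\smallskip
\noindent{\it Derivatives.} We work in an orthonormal eigenbasis of $W$, with eigenvalues $x_1,\dots,x_d$. Let dots denote derivatives at $u=0$ along the line $A+uH$. Differentiating $zW=A+uH$ gives
$$
U:=z\dot W=H-\dot zW,\qquad\ddot zW+2\dot z\dot W+z\ddot W=0 .
$$
Differentiating $\Psi(W)=b$ gives $\la\nabla\Psi,\dot W\ra=0$ and $\la\nabla\Psi,\ddot W\ra=-D^2\Psi[\dot W,\dot W]$. Pairing the last displayed identity with $\nabla\Psi$, we find $6Qz\ddot z=D^2\Psi[U,U]$. Therefore
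\begin{equation}\label{hess}
D^2\Phi(A)[H,H]=2\dot z^2+\frac1{3Q}\sum_{i,j}g'[x_i,x_j]U_{ij}^2 .
\end{equation}
The derivative of the unit vector $q(W)/\sqrt Q$ is orthogonal to this vector. Its length is at most $Q^{-1/2}$ times the length of the derivative of $q(W)$. Hence
\begin{equation}\label{df}
|DF(A)[H]|^2\le\dot z^2+\frac1Q\sum_{i,j}q[x_i,x_j]^2U_{ij}^2 .
\end{equation}
Let $\dot z_k$ and $U_k$ correspond to $H=H_k$. The assumption on $(H_k)$ gives $\sum_k\dot z_k^2\le|\nabla z|^2\le9$, and $\sum_k(H_k)_{ij}^2\le1$ in any orthonormal basis. Since $|W_{ij}|\le1$, the triangle inequality yields
\begin{equation}\label{entries}
\sum_k(U_k)_{ij}^2\le16\qquad\mbox{for all }i,j .
\end{equation}

\smallskip
\noindent{\it Scalar inequalities.} Let $|y|\le|x|<1$. From $r_x-r_y=(x^2-y^2)r_xr_y$ we get
$$
q[x,y]=r_x^2+y(x+y)r_xr_y(r_x+r_y),
$$
so $|q[x,y]|\le r_x^2+4|q(x)|\,|y|r_y$. Also $y^2r_y^2=r_y(r_y-1)\le g(y)$. Thus
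$$
q[x,y]^2\le2r_x^4+32\,q(x)^2g(y).
$$
We bound $r_x^4$ in two ways. First, $g'[x,y]\ge3r_x^4$. To see this, by oddness and continuity we may assume $x>0$ and $y<x$. If $y\ge0$, then $xr_x^4-yr_y^4\ge(x-y)r_x^4$. If $y<0$, then $xr_x^4-yr_y^4\ge xr_x^4\ge(x-y)r_x^4/2$. Second, $(1-x^2)^4\ge1-4x^2$ gives $r_x^4\le1+4q(x)^2$.

Put $\kappa(x,y)=q(x)^2g(y)+q(y)^2g(x)$. By symmetry, for all $x,y\in(-1,1)$,
\begin{align}
q[x,y]^2&\le\tfrac23\,g'[x,y]+32\kappa(x,y),\label{sc1}\\
q[x,y]^2&\le2+8q(x)^2+8q(y)^2+32\kappa(x,y).\label{sc2}
\end{align}

\smallskip
\noindent{\it Conclusion.} We have $\sum_{i,j}\kappa(x_i,x_j)=2Qb$. Insert (\ref{sc1}) into (\ref{df}) and sum over $k$. By (\ref{hess}), the terms containing $\dot z_k$ or $g'$ total at most $2\sum_kD^2\Phi(A)[H_k,H_k]$. By (\ref{entries}), the terms containing $\kappa$ total at most $16\cdot32\cdot2b$. This proves (\ref{key}).

If $b=d$, use (\ref{sc2}) instead, together with $Q\ge d/6$. This gives
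$$
\sum_k|DF(A)[H_k]|^2\le9+16\Big(\frac{2d^2}Q+16d+64d\Big)\le1500\,d . 
$$
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{decay}.} We first symmetrize. The measure $\mu\otimes\mu$ is regular, because the Poincar\'e inequality tensorizes, and its semigroup is $P_t\otimes P_t$. The map
$$
(x,x')\mapsto\frac12\begin{pmatrix}0&Z(x)-Z(x')\\ (Z(x)-Z(x'))^\top&0\end{pmatrix}
$$
is $1$-Lipschitz with values in $\mathcal S_d$, where $d=n+N$. Its image under the semigroup changes sign when $x$ and $x'$ are exchanged, and has spectral norm $\frac12\|P_tZ(x)-P_tZ(x')\|$. By Jensen's inequality in $x'$, it is thus enough to prove the following statement. If $Z$ is $1$-Lipschitz with values in $\mathcal S_d$, and $Z_t=P_tZ$ has a symmetric distribution for every $t\ge0$, then
\begin{equation}\label{goal}
\E\|Z_t\|^2\le Cde^{-t/4}.
\end{equation}

Fix $b\ge1$ and take $z,F,\Phi$ from Lemma \ref{norm}. The maps $F$ and $\nabla\Phi$ are $1$-homogeneous and smooth away from $0$, hence Lipschitz. By (P3), the matrices $H_k=\partial_kZ_t$ satisfy the assumption of the lemma almost everywhere. The derivatives of $F(Z_t)$ and $\nabla\Phi(Z_t)$ vanish almost everywhere on $\{Z_t=0\}$, so this set is omitted from the integrals of derivatives below.

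Put $\phi(t)=\E\Phi(Z_t)$. Since $F$ is odd, $\E F(Z_t)=0$. The Poincar\'e inequality, applied to each entry, gives
\begin{equation}\label{poinc}
\phi(t)=\E|F(Z_t)|^2\le\E\sum_k|DF(Z_t)[\partial_kZ_t]|^2 .
\end{equation}
With $b=d$ and $t=0$, this and the last assertion of Lemma \ref{norm} show that $\E\|Z\|^2\le1500\,d$. The Poincar\'e inequality for the entries of $Z$ also gives $\E|Z|^2\le d^2$. So for any $b\ge1$, (\ref{equiv}) implies
$$
\phi(0)\le C(d+d^2/b).
$$

Since $\nabla\Phi$ is Lipschitz, (P1) shows that $\phi$ is continuous on $[0,\infty)$ and that for $t>0$,
$$
\phi'(t)=\E\la\nabla\Phi(Z_t),\partial_tZ_t\ra=-\E\sum_kD^2\Phi(Z_t)[\partial_kZ_t,\partial_kZ_t].
$$
Hence (\ref{poinc}) and (\ref{key}) give $\phi\le-2\phi'+1024\,b$. Integrating this inequality,
$$
\E\|Z_t\|^2\le\phi(t)\le Ce^{-t/2}(d+d^2/b)+1024\,b\qquad\mbox{for all }t\ge0,\ b\ge1 .
$$
If $de^{-t/4}\ge1$, the choice $b=de^{-t/4}$ proves (\ref{goal}). Otherwise (P2) gives
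$$
\E\|Z_t\|^2\le\E|Z_t|^2\le d^2e^{-2t}\le de^{-t/4},
$$
and (\ref{goal}) holds again. \qed

\end{document}
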